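# Finite subgroups of groups of type VF: sharp dimensions, linearity and cocompact actions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Leary showed that every finite group $Q$ not of prime power order occurs in infinitely many conjugacy classes in some group of type VF. We construct such groups that are linear over $\mathbb Z$ and have dimension at most logarithmic in $|Q|$, and we prove matching lower bounds. The least possible virtual cohomological dimension is $3$ for supersolvable $Q$ and is $n-1$ for $SL_n(\mathbb F_2)$, $n\ge5$. We also construct a group of type VF with no proper cocompact action on a contractible complex. This answers three questions in Leary's paper.

## 1. Introduction

### Previous results

Brown [Br, IX.13.2] proved that a group of type VFP has finitely many conjugacy classes of subgroups of prime power order. Leary and Nucinkis [LN1] found groups of type VF with infinitely many conjugacy classes of finite subgroups. The best general result is the following.

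**Theorem** (Leary [L, Theorem 18]). *If $Q$ is finite and not of prime power order, there is a group $H\rtimes Q$, with $H$ of type F, that has infinitely many conjugacy classes of subgroups isomorphic to $Q$ and finitely many conjugacy classes of other finite subgroups.*

His proof gives $H$ a classifying space of dimension $2|Q|-2$. For cyclic groups of order $pq$, the Conner–Floyd action [CF] gives dimension $4$. Leary leaves three questions open, and to my knowledge they have remained open.

1. Must the virtual cohomological dimension (vcd) depend on $Q$? (Remark before Proposition 21 of [L].)
2. Are the groups linear? (Section 5 of [L].)
3. Does every group of type VF act properly and cocompactly on a contractible complex? (Remark after Proposition 21 of [L].)

The known lower bounds, in [L, Theorem 17 and Proposition 21] and [LN2, §3], concern complexes on which the whole group acts. They do not bound the vcd.

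### New results

For a prime $p$ and a $p$-subgroup $P\le Q$, possibly trivial, let $\Delta_p(P)$ be the poset of $p$-subgroups of $Q$ strictly containing $P$. Put
$$h(Q)=\min\{h\ge0:\ \tilde H_i(\Delta_p(P);\mathbb F_p)=0\ \text{ for all } i\ge h \text{ and all } p,P\}.$$
By [Qu, Propositions 2.1 and 6.1], $\Delta_p(P)$ is homotopy equivalent to the poset of nontrivial elementary abelian $p$-subgroups of $N_Q(P)/P$. So $h(Q)$ is at most the largest rank of an elementary abelian section of $Q$. In particular $h(Q)\le\log_2|Q|$.

Let $\mathcal P$ be the family of subgroups of $Q$ of prime power order, including the trivial subgroup.

**Theorem A.** *Let $Q$ be a finite group not of prime power order. Let $\mathcal F\supseteq\mathcal P$ be a family of subgroups closed under conjugation and taking subgroups. Put $e=h(Q)$ if $\mathcal F=\mathcal P$, and $e=h(Q)+1$ otherwise. Put $d=3$ if $e\le2$, and $d=\max(4,e)$ otherwise. There is a group $G=H\rtimes Q$ with these properties.*

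1. *$H$ has a finite classifying space of dimension at most $d$.*
2. *For $K\in\mathcal F$, all subgroups of $G$ that map isomorphically onto $K$ are conjugate.*
3. *There are splittings $\rho_1,\rho_2,\ldots:Q\to G$ such that, for every subgroup $K\notin\mathcal F$, the subgroups $\rho_n(K)$ are pairwise non-conjugate and have finite normalizers.*
4. *A finite-index subgroup of $G$ embeds in a finitely generated right-angled Artin group. In particular $G\le GL_N(\mathbb Z)$ for some $N$.*

Taking $\mathcal F$ to be the family of proper subgroups gives Leary's theorem, now with linearity and a logarithmic dimension bound.

Given homomorphisms $\rho_1,\rho_2,\ldots:Q\to G$, say that $K\le Q$ *diverges* if the restrictions $\rho_n|_K$ are pairwise non-conjugate.

**Theorem B.** *Let $G$ be of type VFP and let $\rho_n:Q\to G$ be embeddings of a finite group such that $Q$ diverges.*

1. *If every subgroup outside $\mathcal P$ diverges, then $\operatorname{vcd}G\ge h(Q)$.*
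2. *If $p$ is a prime and $Q$ is generated by $r+1$ subgroups, any $r$ of which generate a $p$-group, then $\operatorname{vcd}G\ge r$.*
3. *If $Q$ is solvable, then $\operatorname{vcd}G\ge3$.*

Thus, for $\mathcal F=\mathcal P$, **the dimension in Theorem A is optimal for every $Q$ with $h(Q)\ge4$**. It is also optimal for every solvable $Q$ with $h(Q)\le 2$.

Let $v(Q)$ be the least vcd of a group of type VF with infinitely many conjugacy classes of subgroups isomorphic to $Q$. Let $v^*(Q)\ge v(Q)$ be the least vcd when we also require, as Leary does, finitely many classes of other finite subgroups.

**Corollary C.** *Let $Q$ be finite and not of prime power order.*

1. *$v^*(Q)\le\max(4,\,1+\log_2|Q|)$.*
2. *$v^*(Q)=3$ if $Q$ is nilpotent, and $v(Q)=3$ if $Q$ is supersolvable.*
3. *$v(SL_n(\mathbb F_q))\ge n-1$. For $n\ge5$, $v(SL_n(\mathbb F_2))=n-1$ and $v^*(SL_n(\mathbb F_2))\le n$.*
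4. *$v$ is unbounded even on solvable groups of order $2^a3^b$.*

So the answer to Question 1 is yes. Lemma 4.1 applies to Leary's own examples, so the answer to Question 2 is also yes. The answer to Question 3 is no:

**Theorem D.** *There is a group $\Gamma=\Gamma_0\rtimes\mathbb Z/23$, linear over $\mathbb Z$, such that $\Gamma_0$ has a finite classifying space of dimension at most $3$, but $\Gamma$ has no proper cocompact action on a $\mathbb Z$-acyclic complex. The nontrivial finite subgroups of $\Gamma$ are all conjugate and are self-normalizing.*

I do not determine $v(Q)$ for every $Q$, nor whether dimension $3$ suffices in Theorem A when $e=3$.

**Conventions.** A $G$-complex is a $G$-CW complex, and maps are cellular. A proper cocompact $G$-complex is equivariantly homotopy equivalent to a cocompact flag simplicial $G$-complex of no larger dimension. We make this replacement when needed.

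## 2. Twisted Bestvina–Brady groups

For a finite-dimensional flag complex $L$, let $A_L$ be the right-angled Artin group, $S_L$ its Salvetti complex, and $\tilde S_L$ the CAT(0) universal cover. Each cube of $\tilde S_L$ has a *type*, which is a possibly empty simplex of $L$.

The homomorphism $A_L\to\mathbb Z$ sending every generator to $1$ has as its kernel the Bestvina–Brady group $H_L$ [BB]. It extends to a height function $b:\tilde S_L\to\mathbb R$, affine on cubes. If $\Lambda$ acts on $L$, then $A_L\rtimes\Lambda$ acts on $\tilde S_L$, and the base vertex has stabilizer $\Lambda$. A finite subgroup preserves some cube and preserves $b$, so it fixes a vertex.

We use three results from [L].

* **(L1)** If $K\le\Lambda$ and $L^K=\emptyset$, then $K$ fixes only the base vertex of $\tilde S_L$ (Proposition 8).
* **(L2)** If $\Lambda$ acts freely and cocompactly and $L$ is contractible, then $H_L\rtimes\Lambda$ acts freely and cocompactly on a contractible complex of dimension $\dim L$, namely a level set of $b$ (Theorem 7 and its proof).
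* **(L3)** If a finite subgroup $K\le\Lambda$ fixes a vertex of $L$, then all subgroups of $H_L\rtimes\Lambda$ mapping isomorphically onto conjugates of $K$ are conjugate (Theorem 9).

Leary takes $\Lambda=\mathbb Z\times Q$ and a character that vanishes on $\Lambda$. We use a character that is nonzero on $\mathbb Z$. The kernel then has a single orbit of vertices with finite stabilizers, and this lets us use complexes $L$ that are not contractible.

**Proposition 2.1.** *Let $\mathbb Z\times Q$ act properly and cocompactly on a flag complex $L$ of dimension at most $d$. There are a group $\Gamma=\Gamma_0\rtimes Q$, with $\Gamma_0\le A_L\rtimes\mathbb Z$, and a proper $\Gamma$-complex $M\supseteq\Gamma\times_QL$ such that:*

(a) *Every finite subgroup of $\Gamma$ is conjugate into $Q$. If $K\le Q$ and $L^K=\emptyset$, then $M^K=\emptyset$ and $N_\Gamma(K)=N_Q(K)$.*

(b) *$M$ is $\Gamma$-homotopy equivalent to a cocompact $\Gamma$-complex $Y$ of dimension at most $d$.*

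(c) *For every contractible $Q$-complex $X\supseteq L$, the complex $M_X=M\cup_{\Gamma\times_QL}(\Gamma\times_QX)$ is contractible.*

*Proof.* Let $t$ generate $\mathbb Z$ and put $U=A_L\rtimes(\mathbb Z\times Q)$. Define $\chi:U\to\mathbb Z$ by sending $t$ and every generator of $A_L$ to $1$, and $Q$ to $0$. Let $\Gamma=\ker\chi$ and $\Gamma_0=\Gamma\cap(A_L\rtimes\mathbb Z)$.

The elements of $\Gamma_0$ are the $at^{-\chi(a)}$ with $a\in A_L$. So $\Gamma_0$ acts simply transitively on the vertices of $\tilde S_L$, and the base vertex has stabilizer $Q$ in $\Gamma$.

For a simplex $\sigma$ of $L$, let $D(\sigma)$ be its dual cone: the subcomplex of the barycentric subdivision spanned by the barycentres of simplices containing $\sigma$. It is contractible if $\sigma\neq\emptyset$, and $D(\emptyset)=L$. Put
$$M=\bigcup_{C}\,C\times D(\operatorname{type}C)\ \subseteq\ \tilde S_L\times L,$$
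where $C$ runs over the cubes. The group $U$ acts diagonally, on $L$ through $\mathbb Z\times Q$. The action on $M$ is proper and cocompact, and the part of $M$ over the vertices of $\tilde S_L$ is $\Gamma\times_QL$. Now (a) follows from (L1) and the equivariant projection $M\to L$.

For (c), map $M_X$ to $\tilde S_L$ by projecting $M$ and collapsing each copy of $X$ to its vertex. The space $M_X$ is built from the copies of $X$ by attaching $C\times D(\operatorname{type}C)$ along $\partial C\times D(\operatorname{type}C)$, for the cubes of positive dimension. Since $X$ and these dual cones are contractible, induction over skeleta shows that the map is a homotopy equivalence.

For (b), choose a $Q$-invariant function $c:L\to\mathbb R$, affine on simplices, with $c(ty)=c(y)+1$. Put $\varphi(x,y)=b(x)+c(y)$. Then $\varphi(uz)=\varphi(z)+\chi(u)$. Hence $Y=M\cap\varphi^{-1}(0)$ is a polyhedral complex on which $\Gamma$ acts cocompactly. After subdivision, $(M,Y)$ is a pair of $\Gamma$-complexes.

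Let $s=(\sigma_0<\dots<\sigma_k)$ be a simplex of the barycentric subdivision of $L$. The cubes of type contained in $\sigma_0$ form a disjoint union of flats of dimension $\dim\sigma_0+1$. Over the interior of $s$, the space $M$ is the product of this union with the interior of $s$. On each flat, $b$ is the sum of the coordinates plus a constant. So over $s$ the complex $Y$ has dimension $\dim\sigma_0+k\le\dim\sigma_k\le d$.

Let $F\le\Gamma$ be finite. If $F$ preserves one of these flats, its linear part permutes the coordinates. Its fixed set $R$ in the flat is therefore an affine subspace containing the direction $(1,\ldots,1)$. The space $M^F$ is built by attaching such pieces $R\times s$ along $R\times\partial s$, in order of increasing $\dim s$. The space $Y^F$ is built in the same way from the zero sets of $\varphi$ in these pieces.

Sliding in the direction $(1,\ldots,1)$ retracts both $R\times s$ and $R\times\partial s$ onto their zero sets. By the gluing lemma, $Y^F\to M^F$ is a homotopy equivalence. The equivariant Whitehead theorem gives (b). ∎

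## 3. Contractible complexes of small dimension

Let $Q,\mathcal F,e,d$ be as in Theorem A. Write $\operatorname{Tel}(f)$ for the bi-infinite mapping telescope of a self-map $f$.

**Proposition 3.1.** *There are a finite $Q$-complex $W$ of dimension at most $d-1$, a $Q$-map $f:W\to W$, and a contractible $Q$-complex $X$ such that:*

* *$X$ is obtained from $\operatorname{Tel}(f)$ by attaching finitely many cells of dimension at most $d$;*
* *$X^K\ne\emptyset$ if and only if $K\in\mathcal F$.*

Given maps $r:D\to\Theta$ and $f:D\to D$, let $X(r,f)$ be the union of $\operatorname{Tel}(f)$ and the mapping cylinder of $r$ along one copy of $D$. Our $X$ will have this form.

### 3.1. A projective dimension

Fix a prime $p$ dividing $|Q|$. In §§3.1–3.2, a *module* is a contravariant functor to abelian groups from the category of orbits $Q/P$ with $P$ a $p$-group. Write $\operatorname{pd}N$ for the projective dimension of $N\otimes\mathbb Z_{(p)}$ among $\mathbb Z_{(p)}$-valued modules. A $Q$-complex $E$ gives a complex of modules $P\mapsto C_*(E^P)$, in which cells with $p$-group isotropy contribute free modules.

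The next lemma is essentially known from the theory of higher limits [JMO, Gr]. We include a proof.

**Lemma 3.2.** *The constant module $\underline{\mathbb Z}$ has $\operatorname{pd}\underline{\mathbb Z}\le h(Q)$.*

*Proof.* Write $h=h(Q)$. Every module has a finite filtration whose quotients are each supported on one conjugacy class. So it suffices to show that $\operatorname{Ext}^i(\underline{\mathbb Z}_{(p)},N)=0$ for $i>h$, when $N$ is $\mathbb Z_{(p)}$-valued and supported on the class of $P$.

Let $E$ be a simplicial $Q$-complex with $p$-group isotropy in which every $p$-subgroup has contractible fixed set. Its chains give a free resolution of $\underline{\mathbb Z}$. Let $E^{>P}$ be the set of points whose stabilizer strictly contains $P$. The group $\bar N=N_Q(P)/P$ acts freely on $E^P\setminus E^{>P}$, so the Ext group is the Borel cohomology $H^i_{\bar N}(E^P,E^{>P};N(P))$.

Sending a simplex to its stabilizer gives an equivariant map $E^{>P}\to\Delta:=\Delta_p(P)$. This is a homotopy equivalence by Quillen's fibre lemma, since the fibres are the sets $E^{P'}$. So the Ext group embeds in $H^i_S(\operatorname{Cone}\Delta,\Delta;N(P))$, where $S$ is a Sylow $p$-subgroup of $\bar N$.

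If $S=1$, then $\Delta=\emptyset$ and this group vanishes for $i>0$. Otherwise, for $1\ne R/P\le S$, the poset $\Delta^R$ is contractible through $P'\le P'R\ge R$. These posets are closed under intersection, so their union $\Sigma$ is contractible. Our group is therefore
$$H^{i-1}\big(\operatorname{Hom}_S(C_*(\Delta,\Sigma;\mathbb Z_{(p)}),N(P))\big).$$

Here $C_*(\Delta,\Sigma;\mathbb Z_{(p)})$ is a finite complex of free $\mathbb Z_{(p)}S$-modules with no mod $p$ homology in degrees $\ge h$. If its top degree is at least $h$, the top differential is injective mod $p$. It then splits over $\mathbb Z_{(p)}$, hence over $\mathbb Z_{(p)}S$, and can be cancelled. So the complex is homotopy equivalent to one in degrees less than $h$, and the group vanishes for $i>h$. ∎

Let $V=\coprod_{K\in\mathcal F}Q/K$. Starting from the $0$-skeleton $V$, attach finitely many cells in each positive dimension, all with $p$-group isotropy, to make the fixed set of every $p$-subgroup contractible. Call the result $E_p$. Let $C_i$ be its chain modules and $Z_i$ its modules of reduced cycles. For $i\geq1$, the module $C_i$ is free and
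$$0\to Z_i\to C_i\xrightarrow{\partial}Z_{i-1}\to0$$
is exact.

If $\mathcal F=\mathcal P$, then $\operatorname{pd}C_0=0$, because each orbit in $V$ has isotropy a $p$-group or a $p'$-group. In general $\operatorname{pd}C_0\le h(Q)$: tensoring objectwise with $C_0$ is exact, and it preserves projectives because $V\times Q/P$ has $p$-group isotropy. In both cases the sequence $0\to Z_0\to C_0\to\underline{\mathbb Z}\to0$ gives $\operatorname{pd}Z_0\le\max(e-1,0)$.

Put $j=d-1$ if $d\ge4$, and $j=1$ if $d=3$. Then $j\ge e-1$, so $\operatorname{pd}Z_j=0$. Clearing denominators in a $p$-local section gives a module map
$$\sigma:Z_j\to C_{j+1},\qquad\partial\sigma=a\cdot\mathrm{id},\qquad a\equiv1\pmod p.$$
Put $\psi=1-\sigma\partial\in\operatorname{End}(C_{j+1})$ and $m=1-a$. Then
$$\psi|_{Z_{j+1}}=\mathrm{id},\qquad\partial\psi=m\partial,\qquad p\mid m.\tag{1}$$

### 3.2. One prime at a time

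Let $\Theta_p$ be the $(d-2)$-skeleton of $E_p$. For each $p$-subgroup $P$, the space $\Theta_p^P$ is $(d-3)$-connected, with $H_{d-2}=Z_{d-2}(P)$.

**Lemma 3.3.** *There is a finite $Q$-complex $D_p\supseteq\Theta_p$ of dimension at most $d-1$, a graph if $d=3$, with $p$-group isotropy outside $V$. It has an equivariant retraction $r$ onto $\Theta_p$ and an equivariant self-map $f$, equal to the identity on $\Theta_p$, such that:*

(i) *$X(r,f)^P$ is $\mathbb F_p$-acyclic for every $p$-subgroup $P$;*

(ii) *$f$ is the identity on $H_{d-1}(D_p)$, and $H_{d-2}(D_p)$ is torsion-free.*

*Proof.* For each orbit of $(d-1)$-cells of $E_p$, of type $Q/P$, attach to $\Theta_p$ an orbit of $(d-2)$-spheres of type $Q/P$, based at a vertex fixed by $P$. The module $H_{d-2}$ becomes $Z_{d-2}\oplus C_{d-1}$. Define $r$ on the new spheres so that it induces $\partial:C_{d-1}\to Z_{d-2}$.

*Case $d=3$.* Let $D_p$ be this graph, and define $f$ on the new circles so that it induces $1\oplus\psi$ on $Z_1\oplus C_2$. By (1), modulo $p$ the map $\psi$ is a projection onto $\ker\partial$. So
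$$H_1(D_p^P;\mathbb F_p)\to H_1(\Theta_p^P;\mathbb F_p)\oplus H_1(\operatorname{Tel}(f)^P;\mathbb F_p)$$
is an isomorphism. Mayer–Vietoris gives (i), and (ii) is immediate.

*Case $d\ge4$.* The fixed sets are now simply connected, so $\pi_{d-2}=H_{d-2}$. For each basis element $y$ of the free module $C_d$, attach an orbit of $(d-1)$-cells of the same type along $(0,\partial y)$. This gives $D_p$.

The map $r$ extends over these cells because $\partial^2=0$. Let $f$ have degree $m$ on each new sphere. Since $\partial\psi=m\partial$, the relative Hurewicz theorem lets us extend $f$ over the new $(d-1)$-cells so that it induces $\psi$ on their chains.

Now $H_{d-1}(D_p^P)=Z_d(P)$, and $f$ is the identity on it. Also
$$H_{d-2}(D_p^P)=Z_{d-2}(P)\oplus Z_{d-2}(P),\qquad r(x,y)=x+y,\qquad f(x,y)=(x,my).$$
This proves (ii). By Mayer–Vietoris, the only reduced homology of $X(r,f)^P$ is the direct limit of $Z_{d-2}(P)$ under multiplication by $m$. As $p\mid m$, this proves (i). ∎

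### 3.3. Proof of Proposition 3.1

Glue the complexes of Lemma 3.3 along $V$, for all $p$ dividing $|Q|$. This gives $\Theta\subseteq D$, with maps $r$ and $f$. Property (ii) still holds. Property (i) holds for every prime $p$ and every *nontrivial* $p$-subgroup $P$, because $D^P=D_p^P$.

Attach finitely many free cells of dimension at most $d-1$ to $\Theta$ to obtain a $(d-2)$-connected complex $\Theta'$. Do the same to $D\cup_\Theta\Theta'$ to obtain a $(d-2)$-connected complex $W$. By connectivity, $r$ extends to a retraction $W\to\Theta'$ and $f$ extends to a self-map of $W$. Fixed sets of nontrivial subgroups are unchanged.

The complex $X=X(r,f)$ is simply connected and has all the required properties except perhaps acyclicity. We will change $f$ to achieve this.

Put $J=H_{d-1}(W)/H_{d-1}(D)$. The retraction induces a split surjection $J\to H_{d-1}(\Theta')$. Let $\iota:B\to J$ be the inclusion of its kernel, and let $\pi:J\to B$ be a retraction. Let $J_\infty$ be the direct limit of $J$ under $f_*$. Since $f$ is the identity on $H_{d-1}(D)$, the reduced chain complex of $X$ is quasi-isomorphic over $\mathbb ZQ$, up to a shift, to the cone of
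$$B\to J_\infty.\tag{2}$$
We must make (2) an isomorphism.

**Step 1: permitted changes.** Since $H_{d-2}(D)$ is torsion-free, the exact sequence of $(W,D)$ embeds $J$ in the free $\mathbb ZQ$-module $C_{d-1}(W,D)$ with torsion-free cokernel. Projective $\mathbb ZQ$-modules are injective relative to $\mathbb Z$-split inclusions. So any endomorphism of $J$ that factors through a projective is induced by a map
$$C_{d-1}(W,D)\to H_{d-1}(W)=\pi_{d-1}(W).$$
By changing $f$ on the $(d-1)$-cells outside $D$, we may therefore add any such endomorphism to $f_*$.

For a $\mathbb ZQ$-lattice $T$, write $[T,N]=\hat H^0(Q;\operatorname{Hom}(T,N))$. This is the group of $\mathbb ZQ$-maps $T\to N$ modulo those factoring through projectives. Write $\equiv$ for equality in it.

**Step 2: $[T,B]\to[T,J_\infty]$ is bijective for every lattice $T$.** It suffices to show that the Tate hypercohomology of each Sylow $p$-subgroup $S$ with coefficients in $\operatorname{Hom}(T,\tilde C_*(X))$ vanishes.

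Let $X'$ be the union of the sets $X^P$ with $1\ne P\le S$. The complex $C_*(X,X')$ is bounded and free over $\mathbb ZS$, so we may replace $X$ by $X'$. By (i) and Mayer–Vietoris, $X'$ is $\mathbb F_p$-acyclic. Hence $p$ acts invertibly on the Tate hypercohomology. This is also killed by $|S|$, so it vanishes.

**Step 3: the change.** The ring $[J,J]$ is finite. After replacing $f$ by a power, we may assume $f_*^2\equiv f_*$. Step 2 then says that $u\mapsto f_*\iota u$ is a bijection from $[T,B]$ onto $f_*[T,J]$.

Surjectivity gives $s:J\to B$ with $f_*\iota s\equiv f_*$. Injectivity then gives $s\iota\equiv1$ and $sf_*\equiv s$. Replacing $s$ by $s+(1-s\iota)\pi$, we may assume $s\iota=1$. Put
$$u=f_*\iota+\iota(1-sf_*\iota):B\to J.$$
Then $su=1$ and $us\equiv f_*\iota s\equiv f_*$.

By Step 1 we can change $f$ so that $f_*=us$. For this map, $s$ identifies $J_\infty$ with $B$, and (2) becomes $s\iota=1$. So $X$ is acyclic, hence contractible. ∎

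## 4. Linearity

We use the criterion from the theory of special cube complexes [HW]: a cubical map of nonpositively curved cube complexes that embeds every vertex link as a full subcomplex is injective on fundamental groups.

**Lemma 4.1.** *Let $\Lambda$ be a subgroup of a finitely generated right-angled Artin group $A$. If $\Lambda$ acts freely and cocompactly on a flag complex $L$, then a finite-index subgroup of $A_L\rtimes\Lambda$ embeds in a finitely generated right-angled Artin group.*

*Proof.* Replacing $L$ by $A\times_\Lambda L$, we may assume $\Lambda=A$. Let $C$ be the universal cover of the Salvetti complex of $A$.

Choose, equivariantly, a nonempty finite convex subcomplex $N_v\subseteq C$ for each vertex $v$ of $L$, such that $N_v\cap N_w\ne\emptyset$ whenever $v$ and $w$ are adjacent. This is possible because $L$ has finitely many orbits of edges and finite sets have finite convex hulls. By Helly's property, $N_\sigma=\bigcap_{v\in\sigma}N_v$ is nonempty and convex for every simplex $\sigma$. Put $N_\emptyset=C$ and
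$$\Sigma=\bigcup_\sigma N_\sigma\times T^\sigma\subseteq C\times S_L,$$
where $T^\sigma$ is the torus of $\sigma$. The projection $\Sigma\to S_L$ is a homotopy equivalence, as in Proposition 2.1(c). So $\pi_1(\Sigma/A')=A_L\rtimes A'$ for every $A'\le A$.

At a vertex $x$, the complex $\Sigma$ has the edges of $C$ and one loop for each $v$ with $x\in N_v$. Its link is flag, because the links of $C$ and $S_L$ are flag and each $N_v$ is convex.

The group $A$ is residually finite. Its hyperplane stabilizers are retracts, hence separable. So there is a finite-index normal subgroup $A'$ such that, for every $v$:

(a) the finitely many hyperplanes dual to edges meeting $N_v$ lie in distinct $A'$-orbits;

(b) the finitely many vertices $w$ with $N_w\cap N_v\ne\emptyset$ lie in distinct $A'$-orbits.

Define a finite graph $\Omega$ whose vertices are the $A'$-orbits of hyperplanes of $C$ and of vertices of $L$. Join two orbits if they contain two crossing hyperplanes, or two adjacent vertices of $L$, or a vertex $v$ and a hyperplane crossing $N_v$. There are no loops, by (b) and because crossing hyperplanes correspond to distinct generators of $A$.

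Labelling oriented edges by these orbits gives a cubical map from $\Sigma/A'$ to the Salvetti complex of $\Omega$. It is injective on links, for the same two reasons. For fullness, take two edges at $x$ with adjacent labels.

* If both lie in $C$, their generators commute in $A$, so they span a square.
* If they are the loops of $v$ and $w$, then $v$ is adjacent to an $A'$-translate of $w$. By (b) this translate is $w$, so they span a square.
* If one is the loop of $v$ and the other is an edge $\varepsilon$ of $C$, then an $A'$-translate of the hyperplane of $\varepsilon$ crosses $N_v$. By (a) that hyperplane itself crosses $N_v$. Convexity gives $\varepsilon\subseteq N_v$, so they span a square.

Thus $A_L\rtimes A'$ embeds in the right-angled Artin group of $\Omega$. ∎

Finitely generated right-angled Artin groups are linear over $\mathbb Z$ [DJ]. Linearity passes to finite-index overgroups by inducing representations.

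## 5. Proofs of Theorems A and D

**Proof of Theorem A.** Take $W,f,X$ from Proposition 3.1. The group $\mathbb Z\times Q$ acts properly and cocompactly on $\operatorname{Tel}(f)$. Replace this telescope by an equivalent flag complex $L$ of dimension at most $d$, and transport the finitely many remaining cells of $X$.

Apply Proposition 2.1. The contractible complex $M_X$ is obtained from $M$ by attaching finitely many orbits of cells of dimension at most $d$. Transporting these along $M\simeq Y$, we see that $M_X$ is $\Gamma$-homotopy equivalent to a proper cocompact flag $\Gamma$-complex $L'$ of dimension at most $d$.

A subgroup $K\le Q$ fixes a point of $M_X$ exactly when $K\in\mathcal F$. Indeed, members of $\mathcal F$ fix points of $X$, and the retraction $\Gamma\to Q$ takes every point stabilizer to a member of $\mathcal F$. So $K$ fixes a vertex of $L'$ if $K\in\mathcal F$, and fixes no point of $L'$ otherwise.

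Put
$$H=H_{L'}\rtimes\Gamma_0,\qquad G=H_{L'}\rtimes\Gamma=H\rtimes Q.$$
Property 1 is (L2). By Proposition 2.1(a), a subgroup of $G$ mapping isomorphically onto $K\le Q$ has image in $\Gamma$ conjugate to $K$. So (L3) gives property 2.

Choose a generator $x$ of $A_{L'}$ and put $\rho_n(q)=x^nqx^{-n}\in G$. Let $K\notin\mathcal F$. By (L1), $\rho_n(K)$ fixes exactly one vertex of $\tilde S_{L'}$, and that vertex has height $n$. Since $G$ preserves height, these subgroups are pairwise non-conjugate. Also by (L1), the normalizer of $K$ in $A_{L'}\rtimes\Gamma$ is $N_\Gamma(K)=N_Q(K)$, which is finite. This proves property 3.

Lemma 4.1, applied to $A_L\rtimes\mathbb Z$, gives a finite-index subgroup $\Lambda\le\Gamma_0$ that embeds in a finitely generated right-angled Artin group. A second application, to $A_{L'}\rtimes\Lambda$, gives property 4. ∎

**Proof of Theorem D.** We use the class group obstruction that Swan [Sw] applied to Steenrod's problem. Let $Q=\mathbb Z/23$, let $\zeta$ be a primitive $23$rd root of unity, and put $R=\mathbb Z[\zeta,1/23]$. This Dedekind domain is flat over $\mathbb ZQ$. The prime of $\mathbb Z[\zeta]$ over $23$ is principal, so $\mathrm{Cl}(R)=\mathrm{Cl}(\mathbb Z[\zeta])$, which has order $3$.

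For a finitely generated $\mathbb ZQ$-module $N$, let $\kappa(N)$ be the class of $R\otimes_{\mathbb ZQ}N$ in $G_0(R)/\mathbb Z[R]=\mathrm{Cl}(R)$. This is additive in exact sequences and vanishes on $\mathbb Z$ and $\mathbb ZQ$. For a $Q$-space $T$ with finitely generated total homology, put
$$\kappa(T)=\sum_i(-1)^i\kappa(H_i(T)).$$
Computing with cellular chains gives $\kappa(T)=0$ for every finite $Q$-complex.

By Rim's isomorphism $\tilde K_0(\mathbb ZQ)\cong\mathrm{Cl}(\mathbb Z[\zeta])$ [Ri], some idempotent $\epsilon\in\operatorname{End}(\mathbb ZQ^k)$ has image $\Pi$ with $\kappa(\Pi)\ne0$. Take a finite simply connected free $Q$-complex $\Theta$ of dimension $2$, and attach $k$ free orbits of $2$-spheres at vertices. Let $f$ be a self-map that is the identity on $\Theta$ and induces $\epsilon$ on the new spheres.

Let $L$ be a flag model of $\operatorname{Tel}(f)$ of dimension at most $3$. It is simply connected, and its only reduced homology is $H_2(\Theta)\oplus\Pi$. So $L$ is homotopy equivalent to a finite wedge of $2$-spheres, and $\kappa(L)=\kappa(\Pi)$.

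Apply Proposition 2.1 with $X=\operatorname{Cone}(L)$. Then
$$M_X/\Gamma_0=(M/\Gamma_0)\cup_L\operatorname{Cone}(L)$$
is a classifying space for $\Gamma_0$. Since $M/\Gamma_0\simeq Y/\Gamma_0$, it is homotopy equivalent to a finite complex of dimension at most $3$. Moreover,
$$\sum_i(-1)^i\kappa(H_i(\Gamma_0))=\kappa(Y/\Gamma_0)-\kappa(L)=-\kappa(\Pi)\ne0.$$

Suppose $T$ were an acyclic proper cocompact $\Gamma$-complex. Then $T/\Gamma_0$ would be a finite $Q$-complex whose homology is $H_*(\Gamma_0)$ as a $\mathbb ZQ$-module. The sum above would vanish, a contradiction.

The statement about finite subgroups is Proposition 2.1(a). Linearity follows from Lemma 4.1. ∎

## 6. Lower bounds

We apply Smith theory to sequences of chains. The nerve argument follows [L, Theorem 17] and [LN2, §3]. For another coarse form of Smith theory, see [HS].

**Proposition 6.1.** *Let $G$ be of type VFP with $\operatorname{vcd}G=d\ge1$, and let $\rho_n:Q\to G$ be homomorphisms. Let $P_1,\ldots,P_l$ be $p$-subgroups of $Q$ such that every $P_I=\langle P_i:i\in I\rangle$ either is a $p$-group or diverges. Let $\mathcal N$ be the simplicial complex of sets $I$ for which $P_I$ is a $p$-group. Then $H_i(\mathcal N;\mathbb F_p)=0$ for all $i\ge d$.*

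*Proof.* All chains have coefficients in $\mathbb F_p$. Give $G$ a left-invariant word metric. Let $E$ be the order complex of the poset of nonempty finite subsets of $G$. This is a classifying space for proper actions. The subsets of diameter at most $R$ span a cocompact subcomplex $E_R$.

Let $\mathcal C$ be the chain complex of sequences $(c_n)$ of chains that are all supported in a single $E_R$, modulo sequences that are eventually zero. The group $Q$ acts on the $n$th term through $\rho_n$. There is an augmentation to the nonzero vector space $\Phi=\prod_n\mathbb F_p/\bigoplus_n\mathbb F_p$.

For $K\le Q$, define subcomplexes $\mathcal C(K)\subseteq\mathcal D(K)\subseteq\mathcal C$ as follows.

* In $\mathcal C(K)$, each $c_n$ is supported in the fixed set of $\rho_n(K)$.
* In $\mathcal D(K)$, there is an $R$ such that each $c_n$ is supported in the subcomplex $E_R(n,K)$ spanned by the sets $S$ with $\operatorname{diam}(\rho_n(K)S)\le R$.

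The poset map $S\mapsto\rho_n(K)S$ is a deformation retraction of $E_R(n,K)$ onto $E_R^{\rho_n(K)}$. So $\mathcal C(K)\to\mathcal D(K)$ is a homology isomorphism.

If $K$ diverges, then $\mathcal D(K)=0$. Indeed, if $E_R(n,K)\ne\emptyset$, then $\rho_n|_K$ is conjugate to a map into the ball of radius $R$. For fixed $R$ this happens for only finitely many $n$.

**Step 1: fillings.** Choose a finite-index subgroup $H$ of type FP. Let $F_*$ be a resolution of $\mathbb F_p$ of length $d$ by finitely generated projective $\mathbb F_pH$-modules. Since $C_*(E)$ is a free resolution, there are $H$-equivariant augmentation-preserving chain maps $\alpha:C_*(E)\to F_*$ and $\beta:F_*\to C_*(E)$, and an $H$-equivariant homotopy $s$ with
$$1-\beta\alpha=\partial s+s\partial.$$

The image of $\beta$ lies in a single $C_*(E_R)$. By cocompactness, for each $R$ there is an $R'$ such that $s$ takes any simplex of $E_R$ to a chain whose vertices, as subsets of $G$, lie within Hausdorff distance $R'$ of the vertices of that simplex. So $s$ acts on $\mathcal C$ and preserves every $\mathcal D(K)$.

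For a reduced cycle $z$ of $E$, write $\alpha z=\partial w$. Then $z=\partial(sz+\beta w)$. Applying this termwise shows that $\mathcal C$ is a resolution of $\Phi$. If $z$ has degree at least $d$, then $\alpha z=0$ and $z=\partial sz$. Hence
$$H_i\Big(\sum_{k=1}^l\mathcal D(P_k)\Big)=0\qquad(i\ge d).\tag{3}$$

**Step 2: $\mathcal C(P)$ resolves $\Phi$ for every $p$-subgroup $P$.** We use induction on $|P|$; the trivial group was treated in Step 1. Take $P_0\lhd P$ of index $p$ and $\tau\in P\setminus P_0$. Let $\mathcal A$ and $\mathcal B$ be the augmented complexes of $\mathcal C(P_0)$ and $\mathcal C(P)$. By induction $\mathcal A$ is acyclic.

Let $\{\mu,\nu\}=\{1-\tau,(1-\tau)^{p-1}\}$, in either order. The Smith sequence
$$0\to\nu\mathcal A\oplus\mathcal B\to\mathcal A\xrightarrow{\ \mu\ }\mu\mathcal A\to0$$
is exact, since it is exact for each $n$ and $R$. Therefore
$$H_{i+1}(\mu\mathcal A)\cong H_i(\nu\mathcal A)\oplus H_i(\mathcal B).\tag{4}$$

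By Serre's construction [Br, VIII.11], $E$ is $G$-homotopy equivalent to a finite-dimensional complex. So there is a cellular $G$-homotopy from the identity of $E$ to a map into a finite-dimensional skeleton. The resulting chain homotopy acts on $\mathcal C$, preserves $\mathcal C(P_0)$, and commutes with $\tau$. Hence $\mu\mathcal A$ and $\nu\mathcal A$ have no homology in large degrees. Descending induction using (4), for both orders of $\mu$ and $\nu$, shows that $\mathcal B$ is acyclic.

**Step 3: the nerve.** Every element of $P_I$ is a product of at most $|Q|$ elements of the $P_i$ with $i\in I$. Consequently
$$E_R(n,P_I)\subseteq\bigcap_{i\in I}E_R(n,P_i)\subseteq E_{(2|Q|+1)R}(n,P_I).$$

Take the Mayer–Vietoris resolution of the chains of $\bigcup_kE_R(n,P_k)$. Form the product over $n$ modulo the direct sum, and then the direct limit over $R$. These operations are exact. The result is a finite resolution of $\sum_k\mathcal D(P_k)$ whose $i$th term is $\bigoplus_{|I|=i+1}\mathcal D(P_I)$.

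Each $\mathcal D(P_I)$ resolves $\Phi$ if $I\in\mathcal N$, and is zero otherwise. So $\sum_k\mathcal D(P_k)$ has homology $H_*(\mathcal N;\mathbb F_p)\otimes\Phi$. Now apply (3). ∎

**Proof of Theorem B.** Since $Q$ diverges, $G$ is infinite and $\operatorname{vcd}G\ge1$.

(1) Apply Proposition 6.1 to the list of all members of a nonempty $\Delta_p(P)$. A subgroup generated by some of them is either a $p$-group or outside $\mathcal P$, so the hypothesis holds. The complex $\mathcal N$ is the nerve of the cover of $\Delta_p(P)$ by the sets $\{P':P'\ge P_i\}$. Every nonempty intersection has a least element, so $\mathcal N\simeq\Delta_p(P)$.

(2) Here $\mathcal N$ is the boundary of an $r$-simplex, so $r-1<\operatorname{vcd}G$.

(3) Suppose $\operatorname{vcd}G\le2$. We first show that $N_G(P)/P$ is VFP with vcd at most $2$, for every finite $p$-subgroup $P$ of $G$.

Hamilton [Ha, §7] proved that in a group of type VFP over $\mathbb F_p$, centralizers of finite $p$-subgroups are VFP over $\mathbb F_p$. So a torsion-free finite-index subgroup $C\le C_G(P)$ is $\mathrm{FP}_2$ over $\mathbb F_p$, and $\operatorname{cd}C\le2$. In particular $C$ is finitely generated. Its relation module $N$ is projective over $\mathbb ZC$, and $N/pN$ is finitely generated.

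Write $N$ as a summand of a free module $F$. There is a summand $F_0$ of $F$, spanned by finitely many basis elements, with $N\subseteq F_0+pN$. Then
$$N\subseteq\bigcap_k(F_0+p^kF)=F_0.$$
So $N$ is a summand of $F_0$, and $C$ is of type FP. Since $C$ embeds with finite index in $N_G(P)/P$, the claim follows.

We now show, by induction on $|Q|$, that such a group $G$ has finitely many conjugacy classes of subgroups isomorphic to a solvable group $Q$. If $Q\ne1$, it has a nontrivial normal $p$-subgroup $P_0$. The copies $P$ of $P_0$ in $G$ fall into finitely many conjugacy classes, by Brown's theorem. For each $P$, the copies of $Q/P_0$ in $N_G(P)/P$ fall into finitely many classes, by induction. This completes the induction. Since $\operatorname{Aut}(Q)$ is finite, $Q$ cannot diverge. ∎

## 7. Proof of Corollary C

(1) Apply Theorem A to the family of proper subgroups.

(2) The lower bounds are Theorem B(3). If $Q$ is nilpotent, each $\Delta_p(P)$ is empty or has a greatest element. So $h(Q)=0$, and Theorem A gives $d=3$ for every family.

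Let $Q$ be supersolvable, and let $\bar Q$ be a smallest quotient not of prime power order. It has a normal subgroup $N$ of prime order, and $\bar Q=N\rtimes P$ with $P$ a $p$-group for a different prime $p$. By minimality, $P$ either has order $p$ or acts faithfully on $N$. So all Sylow subgroups of $\bar Q$ are cyclic and $h(\bar Q)\le1$.

Theorem A with $\mathcal F=\mathcal P$ gives $H\rtimes\bar Q$ of vcd at most $3$. The preimages in $H\rtimes Q$ of the subgroups $\rho_n(\bar Q)$ are pairwise non-conjugate copies of $Q$.

(3) The root subgroups in positions $(1,2),\ldots,(n-1,n),(n,1)$ generate $SL_n(\mathbb F_q)$. Any $n-1$ of them generate a unipotent group. Theorem B(2) gives the lower bound.

For the upper bounds it suffices, by Theorem A, to show that $Q=SL_n(\mathbb F_2)$ has $h(Q)\le n-1$.

For $p=2$, the poset $\Delta_2(P)$ is contractible unless $N_Q(P)/P$ has no nontrivial normal $2$-subgroup [Qu, Proposition 2.4]. In the remaining case, the Borel–Tits theorem shows that $N_Q(P)/P$ is a Levi factor. Then $\Delta_2(P)$ is homotopy equivalent to its building [Qu, Theorem 3.1], which has dimension at most $n-2$.

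For odd $p$ dividing $|Q|$, a Sylow $p$-subgroup lies in $C\wr S_k$ with $C$ cyclic and $k\le n/2$ [We]. Since $p^k\nmid k!$, every $p$-subgroup is generated by at most $k+(k-1)\le n-1$ elements. So elementary abelian $p$-sections have rank at most $n-1$, as required.

(4) Let $k\ge1$ and $N=2^k$. For $1\le i\le k$, let $x_i$ be the product of the disjoint transpositions $(j,j+1)$, over those $1\le j<N$ with $2$-adic valuation $i-1$.

These permutations generate a $2$-group, by induction on $k$. Indeed, they commute with $j\mapsto N+1-j$. They act on the pairs $\{j,N+1-j\}$ through the corresponding group for $k-1$, and the kernel of this action is an elementary abelian $2$-group.

Let the $x_i$ permute the coordinates of $\mathbb F_3^N$. Add the affine involutions $y:u_1\mapsto-u_1$ and $z:u_N\mapsto1-u_N$, each fixing the other coordinates. Let $Q$ be generated by these $k+2$ elements. Their linear parts generate a $2$-group. So $Q$ is solvable of order $2^a3^b$, and its point stabilizers are $2$-groups.

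A common fixed point of all the generators would be a constant vector with $u_1=0$ and $2u_N=1$. There is none, so $Q$ is not a $2$-group. If we omit $y$ or $z$, the remaining generators fix a constant vector. If we omit $x_i$, they fix a vector that jumps once, from $0$ to $1/2$, between positions $2^{i-1}$ and $2^{i-1}+1$. So any $k+1$ of the generators generate a $2$-group, and Theorem B(2) gives $v(Q)\ge k+1$. ∎
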